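\documentclass[leqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\LL{\mathbb L}
\newcommand\Gm{\mathbb G_m}
\newcommand\J{\mathsf J}
\newcommand\pt{\mathsf{pt}}
\newcommand\T{\mathsf T}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\fM{\mathfrak M}
\newcommand\fS{\mathfrak S}
\newcommand\fU{\mathfrak U}
\newcommand\fX{\mathfrak X}
\newcommand\fZ{\mathfrak Z}
\newcommand\ch{\operatorname{ch}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Coh{\operatorname{Coh}}
\newcommand\Stab{\operatorname{Stab}^\dagger}
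\newcommand\qn[1]{\langle#1\rangle}

\newtheorem{Main}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{DT cohomology is spanned by rank $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective Calabi-Yau 3-fold with $H^1(\cO_X)=0$. We show that its cohomological DT invariants, for sheaves of any rank or for Bridgeland semistable complexes, are finite \emph{linear} combinations of the vanishing cycle cohomologies of its Hilbert schemes of curves.

So, up to Tate twist, every indecomposable Hodge structure in the DT theory of $X$ already occurs in rank 1. The same coefficients give linear formulae for the numerical invariants.
\end{abstract}
\maketitle

Let $(X,H)$ be a smooth polarised complex projective 3-fold with $K_X\cong\cO_X$ and $H^1(\cO_X)=0$. Feyzbakhsh and Thomas \cite{FT1} proved that the Joyce-Song invariant $\J(v)\in\Q$ of Gieseker semistable sheaves of class $v$ is a universal polynomial in rank 1 invariants. They assumed the conjecture of Bayer-Macr\`i-Toda, an assumption since removed by Li-Liu-Perry-Zhao \cite[Theorem 6.1]{LLPZ} and Rekuski \cite[Section 5]{Re}.

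We strengthen this theorem in three ways. It holds for cohomology groups as well as numbers, it holds for complexes as well as sheaves, and the polynomial can be taken to be linear.

Fix orientation data on $X$ compatible with direct sums; this exists by \cite{JU}. Moduli stacks of sheaves or complexes then carry a sheaf of vanishing cycles $\varphi$ \cite{BBBJ}, whose cohomology groups are monodromic mixed Hodge structures. Let $K^\oplus$ be the \emph{split} Grothendieck ring of such structures, tensored with $\Q$. It has a basis given by the indecomposable ones, so the class
$$
[H^*]\ :=\ \sum\nolimits_i\,[H^i]\,z^i\ \in\ K^\oplus(\!(z)\!)
$$
remembers each $H^i$ up to isomorphism. Let $y$ be the class of $\LL^{1/2}$, which sits in degree 1. Taking a logarithm as in \cite{KS} defines invariants $\J^{\rm coh}(v)\in K^\oplus(\!(z)\!)$; see \eqref{log}. In the absence of strictly semistable objects $\J^{\rm coh}(v)=[H^*(M(v),\varphi)]$, where $M(v)$ is the moduli space. For a rank 1 class $u$ the space $M(u)$ of torsion free sheaves consists of
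$$
\T\ :=\ \#H^2(X,\Z)_{\rm tors}
$$
copies of a Hilbert scheme of subschemes of dimension $\le1$.

By a \emph{stability condition} we mean Gieseker stability, tilt stability (for classes of finite slope), or any point of the connected component $\Stab(X)$ of Bridgeland's space which contains the double tilt conditions of \cite{BMT,BMS}.

\begin{Main}\label{main}
Fix a stability condition and a class $v$ of any rank. There are rank $1$ classes $u_1,\dots,u_k$, and rational functions $a_i\in\Q(y)$ regular at $y=-1$, such that
$$
\J^{\rm coh}(v)\ =\ \sum_{i=1}^k a_i(y)\,\big[H^*(M(u_i),\varphi)\big]
\qquad\text{and}\qquad
\J(v)\ =\ \sum_{i=1}^k a_i(-1)\,\J(u_i).
$$
The same is true of any product of such invariants. The curves parameterised by the $M(u_i)$ may be required to have degree greater than any given number.
\end{Main}

The formula is universal: it holds, with the same $u_i$ and $a_i$, in every theory obeying the wall crossing axioms of Definition \ref{theory}. For Gieseker stability the numerical formula can be chosen to depend only on $v$, $H$ and the topology of $X$, as in \cite{FT1}. Together with Pardon's proof of the MNOP conjecture \cite{Pa}, it makes $\J(v)$ a finite linear combination of disconnected Gromov-Witten invariants. We explain both points in Section \ref{last}.

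Linearity has a consequence which makes no mention of formulae.

\begin{Main}\label{summand}
Let $\fM$ be a moduli stack of semistable objects of fixed class on $X$, or a finite product of such stacks. There are finitely many rank $1$ classes $u_i$ with the following property. Every indecomposable direct summand of every $H^j(\fM,\varphi)$ is, up to a half-integral Tate twist, a direct summand of some $H^l(M(u_i),\varphi)$.
\end{Main}

\subsection*{Products}
The main new point is that \emph{the linear span of the rank $1$ invariants is a ring}. Given a rank 1 class $u$ and the class $v$ of a 2-dimensional sheaf, we study the rank 1 class
$$
u+v(-n),\qquad n\gg0.
$$
It has no semistable objects a bounded distance below the wall on which $u$ and $v(-n)$ have equal slope (Proposition \ref{empty}). So its invariant is a sum of wall crossing terms, all but one of which can be handled by induction. The remaining term is not the product of the invariants of $u$ and $v$, because points can move from one factor to the other. It is a product of generating series, with the series of $v$ weighted by an Euler pairing. These weights are what finish the proof: by iterating we obtain enough of them to pick out single coefficients.

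\subsection*{Earlier work}
The extensions to complexes and to refined invariants are both proposed in the Outlook of \cite{FT1}. Lowering the rank by subtracting $[\cO_X(-n)]$ is the idea of \cite{FT0,FT1}, and the case $u=[\cO_X]$ above is dual to the wall crossing of \cite{FT1}. We give new, short proofs of what we need from those papers. Formulae for curve counts in terms of rank 0 invariants appear in \cite{AFKPS,Fe}, and the descent in Proposition \ref{empty} is in the spirit of \cite{MS}. For sheaves of dimension 1 we use Toda's wall crossing \cite{To10}. Our two main external inputs are the inequality of \cite{LLPZ} and the hyperbolic localisation of $\varphi$, due to Kinjo-Park-Safronov \cite{KPS} and Descombes \cite{De}.

\subsection*{Outlook}
Our coefficients come from a recursion, and we have no closed formula for them. We do not know whether a single Hilbert scheme suffices in Theorem \ref{summand}, nor whether $\J(v)$ is linear in the \emph{connected} Gromov-Witten invariants. The method says nothing about other components of the space of Bridgeland stability conditions, should there be any.

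\setcounter{tocdepth}{1}
\tableofcontents

\section{Stability conditions}

Let $K(X)$ be the numerical Grothendieck group and $\pt\in K(X)$ the class of a point. Write
$$
\ch_H(v)=(r,c,s,d):=\tfrac1{H^3}\big(\!\ch_0H^3,\ \ch_1\!.H^2,\ \ch_2\!.H,\ \ch_3\big)(v),\qquad \Delta:=c^2-2rs.
$$
These numbers have bounded denominators. We write $c^b,s^b,d^b$ for their analogues for $e^{-bH}\!\ch$. For $w>b^2/2$, tilt stability \cite{BMT,BMS} is defined by the slope $\nu_{b,w}=(s-wr)/c^b$ on the heart $\cA_b$ obtained by tilting $\Coh(X)$ at slope $b$. Our conventions are those of \cite[Section 1]{FT1}.

\subsection{Chords}
A \emph{chord} $\ell$ is the open segment joining two points $b=b_1$ and $b=b_2>b_1$ of the parabola $w=b^2/2$. Its \emph{length} is $L:=b_2-b_1$ and its gradient is $\beta:=(b_1+b_2)/2$. Let $\cS_\ell$ consist of $0$ and the $\nu_{b,w}$-semistable objects of $\cA_b$ of slope $\beta$, where $(b,w)\in\ell$. It is independent of the choice of this point, and every tilt semistable object of finite slope belongs to some $\cS_\ell$.

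Set $e^b=(1,b,b^2/2,b^3/6)$. We say that $v$ \emph{lies on} $\ell$ if
\begin{equation}\label{pqm}
\ch_H(v)\ =\ p\,e^{b_2}-q\,e^{b_1}-(0,0,0,m),\qquad p,q\ge0,\quad p+q>0.
\end{equation}
The class of any nonzero object of $\cS_\ell$ lies on $\ell$, since it has slope $\beta$ and $c^b>0$ along the whole chord. The coordinates $p,q,m$ are additive, and
\begin{equation}\label{basic}
r=p-q,\qquad c=pL+rb_1=qL+rb_2,\qquad \Delta=pqL^2.
\end{equation}
A class which lies on some chord lies on exactly one of each length, and $p,q$ are nonincreasing functions of $L$. Regard a cubic polynomial $f$ as the linear form with $e^b\mapsto f(b)$. Differentiating \eqref{pqm} in $L$ and applying $(x-b_1)^2(x-b_2)$ and $(x-b_1)(x-b_2)^2$ gives $pL^2b_2'=6m'=-qL^2b_1'$. So the chords of a class are nested, and
\begin{equation}\label{dm}
\frac{dm}{dL}\ =\ \frac{\Delta}{6(p+q)}\,.
\end{equation}

Evaluated at the midpoint of $\ell$, the inequality \cite[Theorem 1.1]{LLPZ} reads as follows.

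\begin{Thm}[Li-Liu-Perry-Zhao]\label{BG}
There is a constant $C=C(X,H)\in\Q_{>0}$ such that $m\ge-C\sqrt\Delta$ for every chord $\ell$ and every nonzero object of $\cS_\ell$.
\end{Thm}

A chord is a \emph{wall} for $v$ if $v$ is a sum of two classes which lie on it and whose vectors $(p,q)$ are not proportional. This depends only on $(r,c,s)$. We use two standard facts; see \cite{BMS} and \cite[Propositions 1.3, 1.4 and Appendix A]{FT1}.

\begin{itemize}
\item[(S1)] A class has finitely many walls of length $\ge L_0$, for any $L_0>0$. Its semistable objects do not change between walls. On a chord of length $L^+$ or $L^-$, just longer or shorter than $\ell$, they are the objects of $\cS_\ell$ which are semistable for the slope $-r/(p+q)$ or $r/(p+q)$ respectively.
\item[(S2)] In the \emph{large volume chamber} $L\gg0$, the semistable objects of rank $\ge0$ are the pure sheaves which are semistable for the reduced Hilbert polynomial with its constant term deleted. In rank 1 these are all torsion free sheaves. In rank $-1$ the semistable objects are the two-term complexes $E$ with $\cH^{-1}(E)$ torsion free, $\cH^0(E)\in\Coh_{\le1}(X)$ and $\Hom(\Coh_{\le1}(X),E)=0$. Then $\cH^{-1}(E)$ is a line bundle.
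\end{itemize}

The \emph{curve class} of a rank 1 class $u$ is $\gamma(u):=\frac12\ch_1(u)^2-\ch_2(u)$. For a torsion free sheaf it is effective or zero, and
\begin{equation}\label{hodge}
H^3\Delta(u)\ =\ 2H.\gamma(u)-H.\big(\!\ch_1(u)-c(u)H\big)^2.
\end{equation}
By the Hodge index theorem, bounding $c$ and $\Delta$ therefore leaves finitely many possibilities for $(\ch_1,\ch_2)$. If $c=\Delta=0$ the sheaf is an ideal sheaf of points twisted by a numerically trivial line bundle. In the same way, a large volume object of rank $-1$ with $c=\Delta=0$ is the shift of a numerically trivial line bundle. Here we use that $\Ext^2$ from a 0-dimensional sheaf to a line bundle vanishes.

\begin{Lem}\label{bounds}
\emph{(a)} If $(r,c,s)$ is fixed, $d$ is bounded above on objects of $\cS_\ell$, uniformly for $L\ge1$.

\emph{(b)} A rank $0$ class has no walls of length $L>c$. Its large volume objects satisfy
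$$
d\ \le\ \frac{s^2}{2c}+\frac{c^3}{24}+Cc.
$$

\emph{(c)} Fix $(c,s)$ and a divisor $D$. Then $\ch_3+D.\ch_2$ is bounded above on the large volume objects of rank $0$ with these invariants.
\end{Lem}

\begin{proof}
For (a), apply Theorem \ref{BG} on each of the finitely many walls and on one chord in each chamber. In (b) we have $p=q=c/L<1$, whereas a summand of nonzero rank would have $p\ge1$ or $q\ge1$. Since $d+m=s^2/2c+cL^2/24$, the bound follows on letting $L\to c$.

For (c), let $F$ be such a sheaf. The first Chern classes of its subquotients are effective of bounded degree, so lie in a finite set. Twisting by $\cO(D)$ thus changes their slopes by a bounded amount. Hence the Harder-Narasimhan factors of $F(D)$ have bounded $(c,s)$, and (b) bounds $\ch_3(F(D))$ above.
\end{proof}

\subsection{Bridgeland stability}
Let $(\beta,w)$ be the midpoint of $\ell$, and let $\cB_\ell$ be the tilt of $\cA_\beta$ at $\nu_{\beta,w}$-slope $\beta$. Set
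\begin{equation}\label{Z}
h:=s^\beta-\tfrac18L^2r,\qquad Z:=-d^\beta+\kappa r+a\,c^\beta+ih,\qquad a>\tfrac1{24}L^2+C+\tfrac2L|\kappa|.
\end{equation}
By Theorem \ref{BG}, \cite[Section 8]{BMS} and \cite[Section 2]{BMSZ}, the pairs $(Z,\cB_\ell)$ form a continuous family of Bridgeland stability conditions with the support property on the lattice $\ch_H(K(X))$. Let $\Stab(X)$ be the connected component containing them.

\begin{itemize}
\item[(S3)] For $\sigma\in\Stab(X)$, the semistable objects of given phase and $\ch_H$ form an open substack of finite type in the stack of complexes \cite[Section 4]{PT}.\footnote{The tilting results of \cite{PT} are proved for an abstract Bogomolov-Gieseker inequality, a combination of the numerator and denominator of the slope with linear coefficients. By \cite[Corollary 1.2]{LLPZ} we have one, namely $h\,(4s^\beta-6Cr)+c^\beta\big((\frac14L^2+6C)c^\beta-6d^\beta\big)\ge0$.} It has a good moduli space \cite[Theorem 7.25]{AHLH}.
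\end{itemize}

So the category $\cP=\cP_\sigma(\phi)$ of semistable objects of phase $\phi$ has finite length, and a class has only finitely many decompositions into classes of objects of $\cP$. For \eqref{Z}, the category $\cP_\ell:=\cP_\sigma(0)$ consists of the extensions
$$
F\to E\to Q[-1],\qquad F\in\cS_\ell,\quad Q\in\Coh_0(X).
$$
We call the objects $Q[-1]$ \emph{points}.

A \emph{slope function} on $\cP$ is a ratio $\tau=\theta/\rho$ of additive functions $K(X)\to\R$ with $\rho>0$ on nonzero objects. On $\cP_\ell$ we also allow $\rho$ to vanish on points. These are then given slope $+\infty$ (if $\theta\ge0$ on them) or $-\infty$ (if $\theta\le0$). An object $E$ is $\tau$-semistable if $\tau(A)\le\tau(E/A)$ for all proper nonzero $A\subset E$. We write $\fM_\tau(v)$ for the stack of such objects of class $v$.

Giving points slope $-\infty$, the function $0/c^\beta$ on $\cP_\ell$ recovers $\cS_\ell$, and $\mp r/c^\beta$ recovers tilt stability at $L^\pm$. If $\ell$ is in the large volume chamber of a class of sheaves of dimension $\ge2$, then by (S2) the function $\chi/c^\beta$ recovers Gieseker stability.

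\section{Walls}

In this Section the constants implicit in $O(\ )$ are independent of $n$.

\subsection{Lowering the rank}
The following is a version of the main geometric result of \cite{FT0}.

\begin{Prop}\label{JS}
Fix $d_0$ and $(r,c,s)$ with $r\ge1$, $\Delta\ge0$. For $n\gg0$ the following hold for every $v$ with $\ch_H(v)=(r,c,s,d)$ and $d\ge d_0$. Set $v_n:=v-[\cO_X(-n)]$.

\emph{(a)} If $\cS_\ell$ contains an object of class $v_n$ then $L>1$ and $q(v_n)<2$.

\emph{(b)} Suppose $v_n=v'+u$, where $v',u$ are classes of nonzero objects of $\cS_\ell$ and $p(v')\ge r$. Then $v'=v$, $u=[\cO_X(-n)[1]]$, and $\ell$ is in the large volume chamber of $v$.
\end{Prop}

\begin{proof}
Let $\ell_n$ be the chord of $v$ with $b_1=-n$. By \eqref{basic} its length is $L_n=n+O(1)$, and $q(v)=O(n^{-2})$ there. By \eqref{dm}, $m(v)\le O(n)$. The class $[\cO_X(-n)[1]]$ lies on $\ell_n$ with $(p,q,m)=(0,1,0)$. So $v_n$ lies on $\ell_n$ with
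$$
p=r+O(n^{-2}),\qquad q=1+O(n^{-2}),\qquad m\le O(n).
$$
Now $\Delta(v_n)=rn^2+O(n)$, and for $L\le L_n$ we have $(p+q)L=\sqrt{(r-1)^2L^2+4\Delta(v_n)}=O(n)$. So \eqref{dm} gives $dm/dL\ge\epsilon nL$ in this range, for some fixed $\epsilon>0$. Theorem \ref{BG} requires $m\ge-O(n)$. Hence objects of class $v_n$ exist only when $L^2\ge L_n^2-O(1)$. Since $pq=\Delta(v_n)/L^2$ and $p-q=r-1$, they satisfy
\begin{equation}\label{pq}
p\ \le\ r+O(n^{-2}),\qquad q\ \le\ 1+O(n^{-2}).
\end{equation}
This proves (a).

In (b) we have $p(v_n)\ge r$, so $pq\ge r$ and $L^2\le L_n^2+O(1)$. Thus $L=L_n+O(1/n)$, and $b_1=-n+O(1/n)$ because the chords are nested. By \eqref{pq}, $p(u)=O(n^{-2})$ and $u$ has rank $0$ or $-1$. Rank 0 would give $0<c(u)=p(u)L=O(1/n)$, which is impossible. So the rank is $-1$ and $c(u)=p(u)L-b_1=n+O(1/n)$, forcing $c(u)=n$. Also $\Delta(u)=p(u)q(u)L^2=O(1)$. Therefore
$$
\ch_H(u(n))=(-1,\,0,\,s',\,d'),\qquad \ch_H(v')=(r,\,c,\,s-s',\,d-d'+ns'),
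$$
where $s'=\Delta(u)/2\ge0$ lies in a fixed finite set. So for $n\gg0$ both classes are in their large volume chambers. By Lemma \ref{bounds}(a) the sum $d+ns'$ of their last entries is bounded above, so $s'=0$. By the discussion after \eqref{hodge}, $u(n)=[\cO_X[1]]$.
\end{proof}

\subsection{Adding a surface}
We now turn to rank 1 classes.

\begin{Lem}\label{rk1}
Suppose a rank $1$ class $u$ lies on $\ell$ with $q<1$. Any decomposition of $u$ into classes lying on $\ell$ has the form $u'+v_1+\dots+v_k$, where $u'$ has rank $1$ and $q(u')<1$, and each $v_i$ has rank $0$ and is in its large volume chamber. Moreover
\begin{equation}\label{drop}
\Delta(u')+L\sum c(v_i)\ \le\ \Delta(u).
\end{equation}
\end{Lem}

\begin{proof}
Each summand has $q<1$, so has rank $\ge0$. Those of rank 0 have $c=qL<L$, and Lemma \ref{bounds}(b) applies. Finally $\Delta=L^2q(q+1)$ in rank 1, and $q(u)-q(u')=\sum c(v_i)/L$.
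\end{proof}

Fix an integer $N$, a rank 1 class $u$, and a rank 0 class $v$ with $c:=c(v)>0$. For $j<N$,
\begin{equation}\label{un}
\ch_H\big(u+v(-n)-j\,\pt\big)=\big(1,\ O(1),\ -cn+O(1),\ d\big),\qquad d\ \ge\ \tfrac12cn^2-O(n).
\end{equation}
Thus $\Delta=2cn+O(1)$. If $\Delta(u)\ge0$, then $u$ and $v(-n)$ lie on a common chord, of gradient $-n+O(1)$ and length $2n+O(1)$.

\begin{Prop}\label{empty}
There is a constant $K$ such that, for $n\gg0$ and $j<N$, no chord of length $L\in\big[\frac43n,\,2n-K\big]$ carries a semistable object of class $u+v(-n)-j\,\pt$.
\end{Prop}

\begin{proof}
Take such an object on a chord of length $L\in[\frac43n,2n]$, and shrink the chord to length $n$. Whenever the object has a nontrivial filtration in $\cS_\ell$, discard its rank 0 factors and continue with its rank 1 factor. If it has no such filtration it remains semistable on slightly shorter chords, by (S1).

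Throughout, $\Delta\le O(n)$ and the length is $\ge n$, so $q=O(1/n)$ and Lemma \ref{rk1} applies. By \eqref{drop} the discarded classes $(0,c_i,s_i,d_i)$ satisfy $\sum c_i=O(1)$. So there are boundedly many of them, and by \eqref{basic} every chord we meet has $b_2=O(1)$.

The $i$th class was discarded on a chord of some length $L_i\in[n,L]$, so $s_i/c_i=-L_i/2+O(1)$. By Lemma \ref{bounds}(b),
$$
d_i\ \le\ \frac{s_i^2}{2c_i}+O(1)\ \le\ -\frac L4\,s_i+O(n).
$$
The final rank 1 object is semistable on a chord with $b_1=-n+O(1)$. By \eqref{pqm} it has $s'=-\frac12qn^2+O(1)$, and by Theorem \ref{BG},
$$
d'\ \le\ \frac{qn^3}6+O(n)\ \le\ -\frac L4\,s'+O(n),
$$
since $n/3\le L/4$. Adding these and using \eqref{un} gives $\frac12cn^2\le\frac14Lcn+O(n)$. Hence $L\ge2n-O(1)$.
\end{proof}

Next we control the decompositions whose rank 0 part has the same degree $c$ as $v$. There are finitely many effective curve classes of each $H$-degree. For each degree choose a divisor $D_0$ taking distinct values on them. Ordering first by degree and then by $D_0$ defines a well-ordering $\prec$ of the effective classes, with least element $0$.

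\begin{Prop}\label{lead}
Suppose $\gamma(u)$ is effective or zero. There is a divisor $D\in8\Pic(X)$ such that the following holds for any fixed $K'$ and $n\gg0$. Let
$$
u(D)+v(-n)-j\,\pt\ =\ u'+v',\qquad j<N,
$$
where $u',v'$ are classes of large volume objects of ranks $1,0$ with $\Delta(u')\le K'$ and $c(v')=c$. Then $\ch_1(u')=\ch_1(u(D))$ and $\gamma(u')\preceq\gamma(u)$.
\end{Prop}

\begin{proof}
First take any $D$, and write $\ch(u(D)-u')=(0,\xi_1,\xi_2,\xi_3)$. Then $H^2.\xi_1=0$. By \eqref{hodge} the pair $(\xi_1,\xi_2)$ lies in a finite set independent of $n$, and by Lemma \ref{bounds}(a) $\xi_3$ is bounded below. We have
$$
\ch(v'(n))\ =\ \ch(v)+\big(0,\ \xi_1,\ \xi_2+nH\xi_1,\ \xi_3+nH.\xi_2-j\big).
$$
So $v'(n)$ has bounded $(c,s)$, and Lemma \ref{bounds}(c) gives
$$
n\,\big(H.\xi_2+D'.H.\xi_1\big)\ \le\ O(1)
$$
for any fixed divisor $D'$. If $\xi_1\ne0$ then $H\xi_1\ne0$ by hard Lefschetz, and some $D'$ makes the bracket positive. Only finitely many $D'$ are needed, so for $n\gg0$ we get $\xi_1=0$ and $H.\xi_2\le0$. Now $\xi_2=\gamma(u')-\gamma(u)$, so we are done unless $H.\xi_2=0$.

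In that case $u'(-D)$ and $v'(n)$ have the same $(r,c,s)$ as $u$ and $v$. So by Lemma \ref{bounds}(a),
$$
\ch_3(u'(-D))+\ch_3(v'(n))\ =\ \ch_3(u)+\ch_3(v)-j+D.\xi_2
$$
is bounded above independently of $D$ and $n$. Taking $D$ to be a large multiple of $8D_0$, we conclude that $D_0.\xi_2\le0$.
\end{proof}

\section{Wall crossing}

\subsection{Theories}
Let $\Bbbk\subset\Q(y)$ be the ring of rational functions regular at $y=-1$, and put
$$
\qn a\ :=\ \frac{y^a-y^{-a}}{y-y^{-1}}\,,\qquad a\in\Z.
$$
At $y=-1$ this is $(-1)^{a-1}a$, so it is a unit of $\Bbbk$ for $a\ne0$. For a commutative $\Bbbk$-algebra $R$ we use the Lie algebra $\bigoplus_{v\in K(X)}R\,e_v$ with $[e_u,e_v]=\qn{\chi(u,v)}e_{u+v}$.

\begin{Def}\label{theory}
A \emph{theory} with values in $R$ assigns to each stack $\fM_\tau(v)$ an element $J_\tau(v)\in R$, depending only on this substack of the stack of complexes, such that the following hold.
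\begin{itemize}
\item[(T1)] The empty stack has invariant $0$. The stack of numerically trivial line bundles has invariant $\T$.
\item[(T2)] Stacks which correspond under a shift, or under tensoring by $\cO(D)$ with $D\in8\Pic(X)$, have the same invariant.
\item[(T3)] For any slope function $\tau$ on any $\cP=\cP_\sigma(\phi)$,
$$
\exp\Big(\sum_vJ_\sigma(v)e_v\Big)\ =\ \prod_{\nu\text{ decreasing}}\exp\Big(\sum_{\tau(v)=\nu}J_\tau(v)e_v\Big).
$$
\end{itemize}
Here $v$ runs over the classes of nonzero objects of $\cP$, and $J_\sigma$ is the invariant for the constant slope function.
\end{Def}

By the Baker-Campbell-Hausdorff formula, (T3) writes $J_\sigma(v)-J_\tau(v)$ as a polynomial in the invariants of proper summands of $v$. We may use either the $J_\tau$ or the $J_\sigma$ for these.

The invariants $\J$ of \cite{JS} form a theory with $R=\Bbbk/(y+1)=\Q$. (The Behrend function identities for complexes are in \cite{To20}; see also \cite[Section 4]{FT0}.) In Appendix \ref{app} we check that $\J^{\rm coh}$ is a theory; the factor 8 in (T2) is there to preserve orientations. There is also a \emph{universal} theory, with values in the polynomial ring on all the stacks modulo (T1)--(T3).

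We now fix any theory, and \emph{take all $n$ to be divisible by $8$}. Let $J(v,L)$ be the invariant of the objects of class $v$ in $\cS_\ell$, where $\ell$ is its chord of length $L$. Let $J_\infty(v)$ be its value for $L\gg0$. Both are zero if $v$ lies on no chord. Apply (T3) to the three slope functions $0/c^\beta$ and $\mp r/c^\beta$ on $\cP_\ell$, and cancel the contribution of points. This gives
\begin{equation}\label{wc}
\exp\Big(\sum_vJ(v,L)e_v\Big)\ =\ \prod_{\nu\text{ decreasing}}\exp\Big(\sum_{\mp r/(p+q)=\nu}J(v,L^\pm)e_v\Big).
\end{equation}
So $J(v,L^-)$ and $J(v,L)$ differ from $J(v,L^+)$ by linear combinations of products $\prod J(v_i,L^+)$. Here $v=\sum v_i$, the $v_i$ are classes of objects of $\cS_\ell$, and the $(p,q)(v_i)$ are not all proportional. In $J(v,L^-)$ a product of two factors has coefficient $\pm\qn{\chi(v_1,v_2)}$, with sign depending only on their $(r,c,s)$.

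\subsection{Reduction to ranks 0 and 1}

\begin{Lem}\label{up}
If $v$ has coordinates $p,q$ at length $L$, then $J(v,L)$ and $J(v,L^+)$ are polynomials in invariants $J_\infty(v')$ of ranks in $[-q,p]$.
\end{Lem}

\begin{proof}
Increase $L$, crossing finitely many walls. The classes $v_i$ arising in \eqref{wc} have $p(v_i)\le p$ and $q(v_i)\le q$. They have $\Delta(v_i)<\Delta(v)$ by \eqref{basic}, so we may induct on $\Delta$.
\end{proof}

\begin{Prop}\label{reduce}
Every $J(v,L)$ is a polynomial over $\Bbbk$ in invariants $J_\infty$ of ranks $0$ and $1$. Moreover, if $r=1$ in Proposition \ref{JS} then, with a sign independent of $d$,
\begin{equation}\label{10}
J_\infty(v_n)\ =\ \pm\T\,\qn{\chi(v(n))}\,J_\infty(v).
\end{equation}
\end{Prop}

\begin{proof}
Let $v$ have rank $r\ge1$, and cross all the walls for $v_n$ starting from $J(v_n,1)=0$. The class $[\cO_X(-n)[1]]$ has $(p,q)=(0,1)$, so cannot be decomposed. Hence by Proposition \ref{JS} the only term involving a factor with $p\ge r$ is the right hand side of \eqref{10}. In every other term all factors have $p<r$ and $q<2$.

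If $r=1$ such factors have rank $\le0$, and so all have rank 0. They are then proportional, so there are no other terms and \eqref{10} follows. If $r\ge2$, Lemma \ref{up} shows that $J_\infty(v)$ is a polynomial in invariants $J_\infty$ of ranks in $[-1,r-1]$, since $\T\qn{\chi(v(n))}$ is a unit.

For $v$ of rank $-r<0$ we use $v+[\cO_X(n)]$ instead. The involution $(r,c,s,d)\mapsto(-r,c,-s,d)$, $b\mapsto-b$ swaps $p$ with $q$ and preserves $m$ and $\Delta$. So the proof of Proposition \ref{JS} applies until its last sentence, which now gives $u=[\cO_X(n)]-k\,\pt$ with $k\ge0$. The term $k=0$ is a unit times $J_\infty(v)$. Thus $J_\infty(v)$ is a polynomial in invariants $J_\infty$ of ranks in $[1-r,1]$ and the $J_\infty(v+k\,\pt)$ with $k>0$. We remove the latter by descending induction on $d$, which Lemma \ref{bounds}(a) permits.

Induction on $|r|$ and Lemma \ref{up} complete the proof.
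\end{proof}

\subsection{Products}

\begin{Lem}\label{formula}
Suppose a rank $1$ class $u$ has $q<1$ at a length $L$ which is not a wall. Then
$$
J(u,L)\ =\sum_{u=u'+v_1+\dots+v_k}\lambda\cdot J_\infty(u')\prod_{i=1}^k\big\langle\chi(u'+v_1+\dots+v_{i-1},\,v_i)\big\rangle J_\infty(v_i),
$$
where the $v_i$ have rank $0$ and $c(v_i)>0$, and \eqref{drop} holds. The coefficient $\lambda\in\Q$ depends only on the $(r,c,s)$ of the summands, and is nonzero for only finitely many of these. It is $1$ if $k=0$. It is $\pm1$ if $k=1$ and $u',v_1$ lie on a common chord longer than $L$.
\end{Lem}

\begin{proof}
Consider a wall of length $L_1>L$. Put $A=\sum J_\infty(v')e_{v'}$ and $M^\pm=\sum J(u',L_1^\pm)e_{u'}$, summing over the classes of ranks 0 and 1 respectively which lie on it. By Lemma \ref{rk1}, in classes with $q<1$ the identity \eqref{wc} says $M^-=\exp(\operatorname{ad}A)M^+$. Apply this at each wall, and then to each $u'\ne u$ by induction on $\Delta$.
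\end{proof}

Only finitely many terms here are nonzero, by Lemma \ref{bounds}(a) and (S3). For a class $v$ of rank 0 or 1 define
$$
F_v\ :=\ \sum_{j\in\Z}J_\infty(v-j\,\pt)\,t^j\ \in\ R(\!(t)\!).
$$
Fix a number $\delta$. Let $\cV\subset R(\!(t)\!)$ be the $t$-adic closure of the $\Bbbk$-span of all $F_u$ of rank 1, and define $\cV_\delta\subset\cV$ in the same way using only classes with $H.\gamma(u)\ge\delta$. All coefficients of any series in $\cV_\delta$ lie in
$$
V\ :=\ \text{the $\Bbbk$-span of }\big\{J_\infty(u)\,\colon\,u\text{ has rank 1 and }H.\gamma(u)\ge\delta\big\}.
$$
For $f\colon\Z\to\Bbbk$ and $F=\sum a_jt^j$ put $F^f:=\sum f(j)a_jt^j$. Let $\cW$ be the $\Bbbk$-span of the functions $j\mapsto\qn{a-j}$, for $a\in\Z$. Any two of them span $\cW$, because
$$
\qn{a-a'}\qn{b-j}\ =\ \qn{b-a'}\qn{a-j}-\qn{b-a}\qn{a'-j}.
$$

\begin{Prop}\label{module}
If $v$ has rank $0$ and $c(v)>0$, then $F_v^f\cdot\cV\subset\cV_\delta$ for all $f\in\cW$.
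\end{Prop}

\begin{proof}
It is enough to show that $F_v^fF_u\in\cV_\delta$ for $u$ of rank 1. We may assume $\gamma(u)$ is effective or zero, since otherwise $F_u=0$. We induct on $c=c(v)$ and, for fixed $c$, on $\gamma(u)$ in the order $\prec$.

Fix $N$. Take $D$ from Proposition \ref{lead} and set $u_n:=u(D)+v(-n)$. By Proposition \ref{empty}, for $n\gg0$ we can choose $L=2n-O(1)$, not a wall, such that $J(u_n-j\,\pt,L)=0$ for all $j<N$. We may assume that the common chord of $u(D)$ and $v(-n)$ is longer than $L$.

Apply Lemma \ref{formula} to each $u_n-j\,\pt$, multiply by $t^j$ and sum. Subtracting $j_0$ points from $u'$ and $j_l$ points from each $v_l$ lowers the $i$th Euler pairing by exactly $j_i$. So on grouping the decompositions modulo $\pt$ we obtain a convergent sum
\begin{equation}\label{series}
\sum_{u_n=u'+v_1+\dots+v_k}\lambda\cdot F_{u'}\prod_{i=1}^kF_{v_i}^{f_i}\ \in\ t^NR[\![t]\!],\qquad f_i\in\cW.
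\end{equation}
Since $\Delta(u_n)=2cn+O(1)$, the inequality \eqref{drop} gives $\sum c(v_i)\le c$. If equality holds it also gives $\Delta(u')=O(1)$.

The term with $k=0$ is $F_{u_n}$, which is in $\cV_\delta$ for $n\gg0$. The terms with $k\ge1$ and all $c(v_i)<c$ are in $\cV_\delta$ by the induction on $c$. The others have $k=1$ and $c(v_1)=c$. By Proposition \ref{lead}, each of these either vanishes modulo $t^N$, or has $\gamma(u')\prec\gamma(u)$ and so is in $\cV_\delta$ by the second induction, or is the term with $u'=u(D)$. By (T2) this last term is
$$
\pm F_u\,F_v^{f_n},\qquad f_n(j)=\big\langle\chi\big(u(D),v(-n)\big)-j\big\rangle.
$$
Thus $F_uF_v^{f_n}\in\cV_\delta+t^NR[\![t]\!]$ for all large $n$. The Euler pairing grows like $n^2$, so two of the $f_n$ span $\cW$. Hence $F_uF_v^f\in\cV_\delta+t^NR[\![t]\!]$ for all $f\in\cW$. Since $N$ was arbitrary and $\cV_\delta$ is closed, we are done.
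\end{proof}

\begin{Thm}\label{ring}
$V$ is a unital subring of $R$ containing all $J_\infty$ of ranks $0$ and $1$.
\end{Thm}

\begin{proof}
Let $u$ have rank 1. For any $N$ and $n\gg0$, \eqref{10} gives
$$
F_{u-[\cO_X(-n)]}\ \equiv\ \pm\T\,F_u^{g_n}\pmod{t^N},\qquad g_n(j)=\qn{\chi(u(n))-j}.
$$
Using two values of $n$, we see that for any $g\in\cW$ the series $F_u^g$ is a limit of linear combinations of rank 0 series $F_v$. So $F_u^{fg}$ is a limit of linear combinations of the $F^f_v$. Let $\cW^2$ be the span of the products $fg$ with $f,g\in\cW$. Proposition \ref{module} now gives
\begin{equation}\label{key}
F^h\cdot G\ \in\ \cV_\delta\qquad\text{for all }F,G\in\cV,\ h\in\cW^2.
\end{equation}
The space $\cW^2$ contains both
$$
\qn j^2-\qn{j+1}\qn{j-1}\ =\ 1\qquad\text{and}\qquad\qn{j+1}^2-\qn j^2\ =\ \qn{2j+1}.
$$
Taking $h=1$ shows $\cV$ is closed under products. It contains $F_{[\cO_X]}=\T+O(t)$, and so also
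$$
\lim_{k\to\infty}\Big(1-\big(1-F_{[\cO_X]}/\T\big)^k\Big)\ =\ 1.
$$
Putting $G=1$ in \eqref{key}, we find that $\cV=\cV_\delta$, and that $\cV$ is preserved by $F\mapsto F^h$ whenever $h$ is a polynomial in $\qn{2j+1}$.

The values $\qn{2j+1}$ have invertible differences in $\Bbbk$, since they reduce to $2j+1$ at $y=-1$. By Lagrange interpolation we can therefore choose $h$ with $h(0)=1$ and vanishing on any given finite set of nonzero integers. Passing to the limit, the constant term of any $F\in\cV$ belongs to $\cV$. So $V$ is precisely the set of constant series in the ring $\cV$, and is itself a ring.

Finally $\cV$ contains $F_u$ for all $u$ of rank 1, and $F_v^f\cdot1$ for all $v$ of rank 0 and $f(j)=\qn{1-j}$. Their constant terms are $J_\infty(u)$ and $J_\infty(v)$.
\end{proof}

\begin{Cor}\label{Pl}
$J_\tau(v)\in V$ for every slope function $\tau$ on every $\cP_\ell$. This covers tilt stability, and Gieseker stability in dimensions $0$, $2$ and $3$.
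\end{Cor}

\begin{proof}
All $J(v,L)$ lie in $V$ by Proposition \ref{reduce} and Theorem \ref{ring}. To deal with points, take a chord with $b_2=0$ and consider the classes $[\cO_X]-k\,\pt$, which have $(p,q)=(1,0)$. For the slope function $0/c^\beta$ with points at $-\infty$, the semistable objects are the twisted ideal sheaves of points. With points at $+\infty$ only the line bundles remain: $I_Z$ has the subobject $\cO_Z[-1]$, and any extension of $Q[-1]$ by a line bundle splits. Comparing the two by (T3) gives
$$
F_{[\cO_X]}\ =\ \T\exp\Big(\sum_{k>0}\qn k\,J(k\,\pt)\,t^k\Big),
$$
where $J(k\,\pt)$ is the invariant of sheaves of length $k$. So these lie in $V$ too.

On an arbitrary $\cP_\ell$, (T3) for the function $0/c^\beta$ now shows that all $J_\sigma(v)$ lie in $V$. Then (T3) for $\tau$ shows the same for $J_\tau(v)$.
\end{proof}

\section{Complexes and dimension one sheaves}

\subsection{From Bridgeland to tilt stability}
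Fix a chord $\ell$ with rational endpoints, and let $\sigma_a$ be the stability condition \eqref{Z}. Write $\bar d:=d^\beta-\kappa r$. The slope of $\sigma_a$ on $\cB_\ell$ is
$$
\mu_a\ =\ a\,\varsigma+\bar d/h,\qquad\text{where}\quad\varsigma:=-c^\beta/h.
$$
The slope $\varsigma$, taken to be $+\infty$ when $h=0$, is a rotation of tilt stability. By \cite[Proposition 14.16 and Lemma 14.17]{BLMNPS} it has Harder-Narasimhan filtrations, and its semistable objects with $h>0$ are those objects of the following categories which have no 0-dimensional subobject:
\begin{itemize}
\item[(i)] $\cS_{\ell'}$, if $c^\beta>0$;
\item[(ii)] $\cC_\beta:=\{E\in\cA_\beta\colon c^\beta(E)=0\}$, if $c^\beta=0$;
\item[(iii)] $\cP_{\ell'}[1]$, if $c^\beta<0$.
\end{itemize}
Here $\ell'$ is the chord of gradient $\beta+h/c^\beta$ through the midpoint of $\ell$. The next Lemma is a uniform version of \cite[Lemma 8.9]{BMS}.

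\begin{Lem}\label{limit}
Fix $v$ with $h(v)>0$, and let $\kappa$ range over a bounded set. For $a\gg0$, an object $E\in\cB_\ell$ of class $v$ is $\sigma_a$-semistable if and only if it is $\varsigma$-semistable and $(\bar d/h)(G)\le(\bar d/h)(E)$ for all $G\subset E$ with $\varsigma(G)=\varsigma(E)$.
\end{Lem}

\begin{proof}
We consider objects $G\in\cB_\ell$ with $0<h(G)\le h(v)$. Since $h$ and $c^\beta$ take values in discrete groups, distinct values of $\varsigma(G)$ differ by at least some $\epsilon>0$, and the chords $\ell'$ lie in a compact family. On them $p+q$ is at most a constant times $c^\beta$. So Theorem \ref{BG} gives a constant $K$ with $\bar d\le Kc^\beta$ on all these $\cS_{\ell'}$. For $\varsigma$-semistable $G$ we deduce that $\mu_a\le(a-K)\varsigma$ in case (i), and $\mu_a\ge(a-K)\varsigma$ in case (iii).

Now let $G$ be $\sigma_a$-semistable. It has no subobject with $h=0$, so its extreme Harder-Narasimhan slopes $\varsigma^\pm(G)$ are finite. Comparing $G$ with the corresponding factors gives
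\begin{equation}\label{est}
\mu_a(G)\le(a-K)\varsigma^-(G)\ \text{ if }\varsigma^-(G)<0,\qquad
\mu_a(G)\ge(a-K)\varsigma^+(G)\ \text{ if }\varsigma^+(G)>0.
\end{equation}
Take $a>K$ so large that $(a-K)(\varsigma(v)-\epsilon)<\mu_a(v)<(a-K)(\varsigma(v)+\epsilon)$.

Suppose $E$ is $\sigma_a$-semistable. If it were not $\varsigma$-semistable then $\varsigma^-(E)\le\varsigma(v)-\epsilon$ and $\varsigma^+(E)\ge\varsigma(v)+\epsilon$, contradicting one of the inequalities \eqref{est}. The condition on $\bar d/h$ is then immediate.

Conversely, suppose $E$ satisfies both conditions but is $\sigma_a$-unstable. If $\varsigma(v)\le0$, its first $\sigma_a$-Harder-Narasimhan factor $G$ must have $\varsigma(G)\le\varsigma(v)-\epsilon$. Then \eqref{est} gives $\mu_a(G)<\mu_a(v)$, which is absurd. If $\varsigma(v)>0$, its last factor has $\varsigma\ge\varsigma(v)+\epsilon$, and the other inequality of \eqref{est} gives a contradiction.
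\end{proof}

In cases (i) and (iii) this limit is semistability for the slope function $\bar d/h$ on $\cP_{\ell'}$, up to shift. Points have slope $-\infty$ and $+\infty$ respectively. So Corollary \ref{Pl} gives
\begin{equation}\label{large}
J_{\sigma_a}(v)\in V\quad\text{for }a\gg0,\quad\text{if }c^\beta(v)\ne0.
\end{equation}
In case (ii), $\cH^{-1}(E)$ is zero or slope semistable of slope $\beta$, and $\cH^0(E)\in\Coh_{\le1}(X)$. The Bogomolov inequality then gives
\begin{equation}\label{rank}
h(E)\ \ge\ \tfrac18L^2\,|r(E)|.
\end{equation}
If $r=0$, the limit is Gieseker semistability of 1-dimensional sheaves.

\subsection{Dimension one sheaves}
Here we follow \cite{To10} and \cite[Section 4]{FT1}.

\begin{Prop}\label{dim1}
The invariants $J(v)$ of Gieseker semistable sheaves of dimension $1$ lie in $V$.
\end{Prop}

\begin{proof}
Take $\beta=0$. For $v$ with $\ch_0=\ch_1=0$, consider objects $E\in\cC_0$ of class $\tilde v:=[\cO_X[1]]+v$. In any short exact sequence in $\cC_0$ with middle term $E$, one of the other two terms is in $\Coh_{\le1}(X)$. For $\vartheta\in\R$, call $E$ \emph{$\vartheta$-semistable} if its subobjects in $\Coh_{\le1}(X)$ have $d\le\vartheta s$ and its quotients in $\Coh_{\le1}(X)$ have $d\ge\vartheta s$. By Lemma \ref{limit} this is $\sigma_a$-semistability for $a\gg0$, where $\kappa$ is chosen so that $\vartheta=(\bar d/h)(\tilde v)$. So we have invariants $J_\vartheta(\tilde v)$, with locally finite walls in $\vartheta$ governed by (T3). We make three observations.

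First, if $s(v)=0$ the only $\vartheta$-semistable objects are shifted line bundles, as in Corollary \ref{Pl}.

Second, $J_0(\tilde v)=0$ if $s(v)$ is fixed and $d(v)\ll0$. Indeed $d(\cH^0(E))\ge0$ for a $0$-semistable $E$, while $d(\cH^{-1}(E))$ is bounded above by Lemma \ref{bounds}(a).

Third, $J_\vartheta(\tilde v)=J_\infty(\tilde v)\in V$ for $\vartheta\ll0$. To see this, note that by (S2) and Lemma \ref{bounds}(a) there is a $K$ such that $d\le K$ for any rank $-1$ subquotient of $E$ with no subobject in $\Coh_{\le1}(X)$. So the maximal subobject of $E$ in $\Coh_{\le1}(X)$ has $d\ge d(v)-K$, and if nonzero it destabilises $E$ for $\vartheta\ll0$. If it is zero, then every quotient of $E$ in $\Coh_{\le1}(X)$ has $d\ge d(v)-K$, so $E$ is $\vartheta$-semistable for $\vartheta\ll0$.

We now show by induction on $s(v)>0$ that $J(v)$ and all $J_\vartheta(\tilde v)$ lie in $V$. On a wall, $\tilde v$ decomposes into one class $\tilde v'$ and classes of semistable 1-dimensional sheaves of slope $\vartheta$. By induction and the first observation, the only wall crossing term which might not be in $V$ is that of the decomposition $[\cO_X[1]]+v$. Across $\vartheta=d(v)/s(v)$ it contributes $\pm\T\qn{\chi(v)}J(v)$. Moving from $\vartheta\ll0$ to $\vartheta=0$ shows that $J(v)\in V$ when $d(v)\ll0$. By (T2) this extends to every $d(v)$. Then all wall crossing terms lie in $V$, and hence so does every $J_\vartheta(\tilde v)$.
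\end{proof}

\subsection{The whole component}

\begin{Lem}\label{local}
Each $\sigma_0\in\Stab(X)$ has a neighbourhood $B$ with the following property. For every $v$ there is a $K$ such that, for all $\sigma,\sigma'\in B$, the invariant $J_\sigma(v)$ is a polynomial in invariants $J_{\sigma'}(v')$ with $\|\!\ch_H(v')\|\le K$.
\end{Lem}

\begin{proof}
Let $B$ be a small ball in the coordinate $Z$. By the support property we may assume that, for any class which has semistable objects somewhere in $B$, the phase of $Z$ changes at rate $<\frac18$ along any segment $[0,1]\to B$. We may also assume that $|Z_{\sigma_0}|\ge\epsilon\|\!\ch_H\!\|$ on these classes.

Move along the segment from $\sigma$ to $\sigma'$. The stack of semistable objects of class $v$ changes at finitely many points, and near each of them stability is given by a slope function on the category $\cP$ at that point \cite[Section 9]{Br}. So by (T3) the invariant changes by polynomials in the invariants of proper summands of the same phase. Treat these summands in the same way along the rest of the segment.

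Let $\phi$ be the phase of $Z_{\sigma_0}(v)$. For every class $v'$ which arises, the phase of $Z_{\sigma_0}(v')$ is within $\frac38$ of $\phi$. So the additive function $\operatorname{Re}(e^{-i\pi\phi}Z_{\sigma_0})$ is at least a fixed positive multiple of $\|\!\ch_H(v')\|$ on all of them. This bounds the $v'$ and shows that the recursion terminates.
\end{proof}

\begin{Thm}\label{all}
$J_\sigma(v)\in V$ for all $\sigma\in\Stab(X)$ and all $v$.
\end{Thm}

\begin{proof}
By Lemma \ref{local} and connectedness it is enough to treat all $v$ for one $\sigma_0$, which we take to be of the form \eqref{Z}. Fix $v$. By the same Lemma there is an $h_0$ for which it suffices to find one nearby $\sigma'$ of the form \eqref{Z} such that $J_{\sigma'}(v')\in V$ whenever $|h(v')|\le h_0$. Choose its chord to have rational endpoints, and $\beta$ to have denominator greater than $8h_0H^3/L^2$.

By shifting we may assume $h(v')\ge0$, and the case $h(v')=0$ is Corollary \ref{Pl}. We induct on $h(v')\in(0,h_0]$. Increase $a$ until Lemma \ref{limit} applies. We cross finitely many walls, whose factors have smaller $h$, so it remains to treat $a\gg0$.

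If $c^\beta(v')\ne0$ we use \eqref{large}. If $c^\beta(v')=0$ then $\beta rH^3\in\Z$. By \eqref{rank} and the choice of $\beta$, either there are no semistable objects or $r=0$. In the latter case Proposition \ref{dim1} applies.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{summand}}\label{last}
Apply Theorem \ref{ring}, Corollary \ref{Pl}, Proposition \ref{dim1} and Theorem \ref{all} to the universal theory. They write any polynomial in the invariants as a $\Bbbk$-linear combination of the $J_\infty(u)$ with $H.\gamma(u)\ge\delta$. Specialising to $\J^{\rm coh}$ and to $\J$ proves Theorem \ref{main}.

By \eqref{log} below and the K\"unneth formula, $[H^*(\fM,\varphi)]$ is a polynomial over $\Q(y)$ in the invariants $\J^{\rm coh}$. So it is a finite linear combination of classes $[H^*(M(u_i),\varphi)]$ with coefficients in $\Q(\!(y)\!)$. Expanding both sides in the basis of indecomposables proves Theorem \ref{summand}.\qed

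\subsection*{Dependence on $X$}
For Gieseker stability, the wall crossing formulae we used depend only on the lattice $K(X)\subset H^{\rm even}(X,\Q)$, the cup product, $c_2(X)$, $H$ and $\T$. Otherwise $X$ entered only through statements that certain stacks are empty, either outside a finite set of classes or once $n$ is large. So the proof treats any finite collection of 3-folds with the same data simultaneously. By Matsusaka's theorem, polarised Calabi-Yau 3-folds with given data fall into finitely many deformation classes, and by the Hodge index theorem the data have finitely many automorphisms. Since $\J(v)$ is deformation invariant \cite{JS}, the numerical formula can be chosen to depend only on these data and $v$.

\subsection*{Gromov-Witten invariants}
Divide the rank 1 generating series of a curve class $\gamma$ by $\T$ and by the MacMahon factor. The result lies in a finite dimensional space of rational functions, determined by $H.\gamma$ and a bound on the genus \cite{BrH,To10}. By \cite{Pa}, its expansion under $-t=e^{i\hbar}$ is the series of Gromov-Witten invariants of class $\gamma$ with possibly disconnected domains and no contracted connected components. This expansion is injective, so finitely many of its coefficients already determine the rational function linearly. Hence each $\J(u_i)$, and so each $\J(v)$, is a finite linear combination of these Gromov-Witten invariants.

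\appendix
\section{The cohomological theory}\label{app}

We check that $\J^{\rm coh}$ satisfies Definition \ref{theory}, using the six functors for mixed Hodge modules on stacks \cite{Tu}. For an open substack $\fU$ of finite type in the stack of complexes without negative Exts, write $[\fU]:=[H^*(\fU,\varphi)]$. The ring $K^\oplus(\!(z)\!)$ contains $\Q(y)\subset\Q(\!(y)\!)$. Form the quantum torus over it with $x^ux^v=y^{-\chi(u,v)}x^{u+v}$. The elements $e_v:=x^v/(y^{-1}-y)$ have the required brackets, and we define $\J^{\rm coh}$ by
\begin{equation}\label{log}
1+\sum_{\tau(v)=\nu}[\fM_\tau(v)]\,x^v\ =\ \exp\Big(\sum_{\tau(v)=\nu}\J^{\rm coh}_\tau(v)\,e_v\Big).
\end{equation}
The products of stacks which enter $\J_\tau^{\rm coh}(v)$ parameterise the direct sum decompositions of objects of $\fM_\tau(v)$, so it depends only on that stack. Since $[B\Gm]=1/(y^{-1}-y)$, we get $\J^{\rm coh}(u)=[H^*(M(u),\varphi)]$ in rank 1. Line bundles are rigid, so (T1) holds.

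\begin{Lem}
$[\fU]$ is unchanged by shifts, and by tensoring with the eighth power of a line bundle $\mathcal L$. So \emph{(T2)} holds.
\end{Lem}

\begin{proof}
The orientation data $o$ is defined on the stack of all perfect complexes. Tensoring by $\mathcal L$ preserves the $(-1)$-shifted symplectic form, and changes $o$ by a $\mu_2$-torsor $\xi$ which is additive for direct sums. Let $\mathcal E$ be the universal complex on $\fU\times X$. Extensions deform over $\mathbb A^1$ to direct sums, so $G\mapsto\xi(\mathcal E\otimes G)$ is a homomorphism $K_0(X)\to H^1(\fU,\mu_2)$. Tensoring by $\mathcal L^8$ changes $o$ by its value on $1+\mathcal L+\dots+\mathcal L^7$. Modulo 2 this class is $(\mathcal L-1)^7=0$.

By compatibility with direct sums, the ratio of $o(\mathcal E[1])$ to $o(\mathcal E)$ is the torsor $o(\mathcal E\oplus\mathcal E[1])$. The cones on scalar multiples of $\operatorname{id}_{\mathcal E}$ join $\mathcal E\oplus\mathcal E[1]$ to $0$ over $\mathbb A^1$, so this is trivial. The shift changes the symplectic form, and hence the local potentials, by at most a sign. Changing this sign pulls back the monodromic Hodge structures $H^i(\fU,\varphi)$ by $-1\colon\mathbb A^1\to\mathbb A^1$. That preserves their isomorphism classes: an isomorphism is $\exp(\frac12\log T_{\rm un})$, where $T_{\rm un}$ is the unipotent part of the monodromy.
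\end{proof}

For (T3) we need the following result of \cite{KPS} and \cite[Theorem 1.2]{De}, the latter in Verdier dual form. Let $\fU_1,\fU_2$ be open substacks of objects of $\cP$ of classes $v_1,v_2$. Let $\fS$ be the stack of exact sequences $E_1\to E\to E_2$ with $E_i\in\fU_i$, and let $\mathrm{gr}$ and $i$ send such a sequence to $(E_1,E_2)$ and $E$. Then
\begin{equation}\label{hyp}
\mathrm{gr}_*\,i^!\varphi\ \cong\ (\varphi\boxtimes\varphi)\otimes\LL^{-\chi(v_1,v_2)/2}.
\end{equation}
In \cite{De} this gives the wall crossing formula in the ordinary Grothendieck ring. To obtain it in the split ring we adapt the argument of Atiyah and Bott \cite{AB}. For quivers with potential the result is due to Davison and Meinhardt \cite{DM}.

\begin{Prop}
$\J^{\rm coh}$ satisfies \emph{(T3)}.
\end{Prop}

\begin{proof}
Let $\fU_{\le\nu}(v)$ and $\fU_{<\nu}(v)$ be the stacks of objects of $\cP$ of class $v$ whose Harder-Narasimhan slopes are all $\le\nu$ or all $<\nu$. By induction it is enough to prove, for $\nu>-\infty$, that
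\begin{equation}\label{step}
[\fU_{\le\nu}(v)]\ =\ \sum_{v_1+v_2=v}y^{-\chi(v_1,v_2)}\,[\fM_\tau(v_1)]\,[\fU_{<\nu}(v_2)].
\end{equation}
Here $\tau(v_1)=\nu$ or $v_1=0$, and the zero class contributes a factor 1.

\smallskip\noindent\textbf{Strata.}
By (S3) the stack of objects of $\cP$ of class $v$ is $\Theta$-reductive \cite{AHLH}. So the stack of exact sequences with terms of given classes is proper over it, and having a subobject of given class is a closed condition. Only finitely many classes occur as subquotients. It follows that all the stacks in \eqref{step} are open.

On this finite set of classes, choose an additive function $\psi$ which is positive where $\tau\ge\nu$ and negative where $\tau<\nu$. We can take $\theta-\nu'\rho$ for a suitable $\nu'<\nu$, adding a small multiple of $\pm|Z|$ if points have slope $\pm\infty$. The Harder-Narasimhan factor $E_1$ of slope $\nu$ of any $E\in\fU_{\le\nu}(v)$ is then the unique subobject maximising $\psi$.

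Stratify $\fU_{\le\nu}(v)$ by the class $v_1$ of $E_1$, and remove the strata in order of decreasing $\psi(v_1)$. Let $\fX$ be the open substack remaining when we reach $v_1$. The sequences of type $(v_1,v_2)$ with middle term in $\fX$ form exactly the stack $\fS$ lying over
$$
\fZ\ :=\ \fM_\tau(v_1)\times\fU_{<\nu}(v_2).
$$
The map $i\colon\fS\to\fX$ is representable, proper and injective on geometric points. It is unramified because $\Hom(E_1,E_2)=0$. So it is a closed immersion; let $j$ be the inclusion of its complement. By \eqref{hyp} and the long exact sequence of the pair, \eqref{step} follows once we show that
$$
H^*(\fS,i^!\varphi)\ \longrightarrow\ H^*(\fX,\varphi)
$$
is split injective. We may assume $v_1\ne0$, since otherwise $\fS=\fX$.

Let $\iota\colon\fZ\to\fS$ be given by direct sum. The contraction principle gives $\mathrm{gr}_*\cong\iota^*$ (see \cite{KPS,De}). Consider the exact triangle
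$$
P:=\iota^*i^!\varphi\ \longrightarrow\ P':=\iota^*i^*\varphi\ \longrightarrow\ Q:=\iota^*i^*j_*j^*\varphi.
$$
The map $H^*(\fZ,P)\to H^*(\fZ,P')$ factors through $H^*(\fX,\varphi)$, so it is enough to split this map.

Let $\pi\colon\fZ\to\overline\fZ$ be the rigidification by the group $\Gm$ which scales $E_1$. Choose a complex $G$ with $\chi(G,v_1)\ne0$. The line bundle $\det R\Hom(G,E_1)$ has nonzero weight; let $\eta$ be its first Chern class.

\smallskip\noindent\textbf{The complex $\pi_*Q$ is bounded.}
Take a fibre $B\Gm$ of $\pi$. By the main theorem of \cite{AHR}, the map $B\Gm\to\fX$ extends to a smooth map $[Y/\Gm]\to\fX$, where $Y$ is an affine scheme with a fixed point. Nearby fixed points define graded objects in $\fZ$, by openness. So after shrinking $Y$, all its fixed points map into $\fS$. The preimage of $\fX\smallsetminus\fS$ is then Deligne-Mumford, so the generator of $H^2(B\Gm,\Q)$ is nilpotent on it. By smooth base change, $\eta$ acts nilpotently on the stalk $H^*(B\Gm,Q)$ of $\pi_*Q$.

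On the other hand, the cone of $\eta\colon\pi_*Q\to\pi_*Q(1)[2]$ is pushed forward from the complement of the zero section in our line bundle. This is a gerbe over $\overline\fZ$ with finite group, so the cone is bounded. Thus $\eta$ is both invertible and stalkwise nilpotent on the cohomology sheaves of $\pi_*Q$ of large degree, and they vanish.

\smallskip\noindent\textbf{Splitting.}
By \eqref{hyp}, $P$ is a shifted Hodge module. Since $\Gm$ is connected, $P=\pi^*\overline P$ for some $\overline P$ concentrated in a single perverse degree $e$. Powers of $\eta$ give $\pi_*P\cong\bigoplus_{k\ge0}\overline P(-k)[-2k]$. Consider the commutative square
$$
\begin{array}{ccc}
\pi_*P&\xrightarrow{\ \eta^N\ }&{}^p\tau_{\ge e}\big(\pi_*P(N)[2N]\big)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\pi_*P'&\xrightarrow{\ \eta^N\ }&{}^p\tau_{\ge e}\big(\pi_*P'(N)[2N]\big).
\end{array}
$$
The top arrow is an isomorphism. For $N\gg0$ so is the right hand arrow, because $\pi_*Q$ is bounded. Therefore the left hand arrow has a retraction. Taking cohomology completes the proof.
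\end{proof}

\end{document}
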